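\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Large values of short Dirichlet polynomials]{Large Values of Short Dirichlet Polynomials with Characters and the Density Exponent $56/25$}
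\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Dirichlet polynomial with arbitrary bounded coefficients and length $(qT)^{\eta}\le N\le (qT)^{1/2}$ has size at least $N^\sigma$ at no more than
\[
(qT)^{56(1-\sigma)/25+o(1)}
\]
well-spaced pairs $(t,\chi)$, where $|t|\le T$ and $\chi$ is a character modulo $q$. The exponent $56/25=2.24$ replaces the $7/3$ of Chen, Gupta and Li and, for $q=1$, the $30/13$ of Guth and Maynard. The zero density estimate with the same exponent follows.

The proof reduces the problem to the matrices $(\sum_k e(\alpha knn'))_{n,n'}$ for a typical real $\alpha$. We go beyond Vinogradov's bound for these by showing that extremal vectors lie in small subspaces which depend only on the denominators of the rational approximations to $\alpha$, and then averaging over the numerators.
\end{abstract}
\maketitle

\section{Introduction}
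This paper bounds the frequency of large values of
\[
D_N(t,\chi)=\sum_{N<n\le 2N}a_n\chi(n)n^{it},\qquad |a_n|\le1,
\]
for the lengths that govern zero density problems. Let $q,T\ge1$ and $Q=qT$. A set $W$ of pairs $(t,\chi)$, with $|t|\le T$ and $\chi$ any character modulo $q$, is \emph{well spaced} if $|t-t'|\ge 1$ for distinct $(t,\chi),(t',\chi)\in W$.

\begin{theorem}[Large value estimate]\label{LV}
Let $Q^{1/3}\le N\le Q^{1/2}$ and
\[
Y=\max\Big(1,\ \min\big\{(Q/N^2)^{1/17},\ (Q^3/N^7)^{1/24},\ (Q^2/N^5)^{1/4}\big\}\Big).
\]
If $|D_N|\ge V$ on a well-spaced set $W$, then
\[
|W|\le Q^{o(1)}\big(N^4V^{-4}+Q^{3/4}Y^{-1/4}N^4V^{-6}\big).
\]
\end{theorem}

Three earlier estimates serve both for comparison and as tools. The mean value theorem and the Hal\'asz--Montgomery--Huxley estimate (\cite{Hu}, \cite[Theorems 9.12 and 9.18]{IK}) give
\begin{align}
|W|&\le Q^{o(1)}(N^2V^{-2}+QNV^{-2}),\label{MVT}\\
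|W|&\le Q^{o(1)}(N^2V^{-2}+QN^4V^{-6}),\label{HMH}
\end{align}
and these need only $\sum|a_n|^2\le Q^{o(1)}N$. Extending the work of Guth and Maynard \cite{GM}, Chen, Gupta and Li \cite[Theorem 1.1]{CGL} proved that for $N\ge Q^{2/3}$,
\begin{equation}\label{CGL}
|W|\le Q^{o(1)}\big(N^2V^{-2}+(Q^{1/2}N^3+q^{4/3}TN^2+QN^{12/5})V^{-4}\big).
\end{equation}
They state this for primitive characters; the general case follows by sorting by conductor.

In the range of Theorem \ref{LV} these bounds are applied to $D_N^2$ and $D_N^3$. The worst case in \cite{CGL} is $T=1$, $N=q^{7/18}$, $V=N^{5/7}$. There they give $q^{2/3+o(1)}$, while Theorem \ref{LV} gives $O(q^{0.636})$. The worst case in \cite{GM} is $q=1$, $N=T^{5/13}$, $V=N^{7/10}$, where $T^{9/13+o(1)}$ becomes $O(T^{0.67})$. Taking all lengths together, we obtain the following.

\begin{theorem}[Uniform large value estimate]\label{UNI}
Fix $\eta>0$. Let $Q^\eta\le N\le Q^{1/2}$ and $\sigma\le1$. If $|D_N|\ge N^\sigma$ on a well-spaced set $W$, then
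\[
|W|\le Q^{\frac{56}{25}(1-\sigma)+o(1)}.
\]
\end{theorem}

Write $N(\sigma,T,\chi)$ for the number of zeros of $L(s,\chi)$ with $\operatorname{Re}s\ge\sigma$ and $|\operatorname{Im}s|\le T$.

\begin{corollary}[Zero-density estimate]\label{ZD}
For $1/2<\sigma<1$ and all $q,T\ge1$,
\[
\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll_\epsilon (qT)^{\frac{56}{25}(1-\sigma)+\epsilon}.
\]
\end{corollary}

Earlier large value estimates give the exponents $5/2$ (Montgomery \cite{Mo}), $12/5$ (Huxley \cite{Hu}) and $7/3$ \cite{CGL} in these two statements, and $30/13$ when $q=1$ \cite{GM}.

In November 2026 Alp\"oge announced a proof, formalized in Lean, of the Riemann hypothesis for Dirichlet $L$-functions; see the accounts of Banks \cite{Ba} and Liu \cite{Li}. That result supersedes Corollary \ref{ZD} together with all its predecessors, so the corollary only records what classical methods yield. It does not supersede Theorems \ref{LV} and \ref{UNI}. For arbitrary coefficients the Lindel\"of hypothesis is exploited through Hal\'asz's method, which requires $V>N^{3/4}$ (see \cite{Pi}), whereas the critical cases above have $V<N^{3/4}$. We use neither hypothesis.

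Amplification is applied to short Dirichlet polynomials, through a mixed cubic trace, in the recent preprint \cite{Mix}. The first stage of our argument appears to be closely related, although we have not made a detailed comparison. That stage proves Theorem \ref{LV} with $Y$ replaced by $1$ and leads to the exponent $9/4$. We claim no priority for it. Our contribution is the factor $Y^{-1/4}$, which takes the exponent below $9/4$.

The change of variables in Lemma \ref{red} is modelled on Garland's local-to-global method \cite{Ga} and on the rearrangement of tensors in \cite{HSSS}. Closed walks in an arithmetic graph, as in Lemma \ref{walks}, are counted in another setting by Helfgott and Radziwi\l\l\ \cite{HR}. The splitting of fractions by greatest common divisor in Lemma \ref{flat} comes from \cite{GM,CGL}.

Montgomery's large value conjecture predicts the exponent $2$ in Theorem \ref{UNI}. We do not reach it; see Remark \ref{last}.

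\subsection{Notation and Conventions}
We assume that $Q$ is large, and $A\lap B$ means $A\ll_\epsilon Q^\epsilon B$ for every $\epsilon>0$. We write $n\sim N$ for $N<n\le2N$, $e(x)=e^{2\pi ix}$, and $\E$ for an average. The symbol $\|\cdot\|$ denotes the distance to $\Z$, the $\ell^2$ norm or the operator norm. A starred sum runs over reduced residues or primitive characters. We use the divisor bound and its consequence $\sum_{n\le x}(n,r)\lap x$, for $r\le Q^{O(1)}$, without comment. Fix a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-4,4]$ and $\hat\psi$ supported in $[-1,1]$. We also need a standard fact about planar lattices.
\begin{itemize}
\item[(L)] A symmetric convex set of area $A$ containing two independent points of a lattice of determinant $d$ contains $O(A/d)$ lattice points. In every case it contains $O(1+A/d)$ pairwise non-proportional lattice points.
\end{itemize}

\section{Sketch outline}
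This section is heuristic and is not used later. Take $T=1$, $q$ prime and $N=q^{3/8}$. We want to bound $\sum|D_N(\chi)|^6$ over those $\chi$ for which $D_N(\chi)$ is not very large.

If this sum is large, there is a function $g$ modulo $q$ whose multiplicative convolution $h$ with $(\overline{a_n})$ concentrates on $[1,4N^2]$. Then $|h(y)|^2$ correlates with $e(ky/q)$ for $k$ up to $K=q/N^2$. Expanding the square and putting $y=znn'$ gives, for each $z$, a bilinear form with matrix
\[
\big(\E_k\,e(\alpha knn')\big)_{n,n'\sim N},\qquad \alpha=z/q.
\]
By positivity we may let $k$ run over products $lp$. With $l$ and $p$ of size $K^{1/2}$, Vinogradov's method bounds the norm by $N^{1/2}K^{-1/4}$. At $N=q^{3/8}$ this exactly matches the mean value theorem.

To do better we take $p\sim P$ with $P$ slightly larger than $K^{1/2}$. The diagonal term shrinks, but off-diagonal terms appear. There is one for each of the few $j\ll PN$ with $\|\alpha j\|$ very small, and it is the adjacency matrix $\Gamma_j$ of the graph $pn-p'n'=j$. We cannot show that $\Gamma_j$ has a spectral gap. However, counting hexagons shows that its large singular values come from a subspace of dimension well below $q^{1/4}$.

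This subspace depends on $j$, but not on the numerator of the approximation $\alpha\approx a/j$. Changing $a$ dilates the set of rows of the matrix modulo $j$, and a random dilate samples a subspace of such small dimension evenly. This gives the saving, once a few rows are discarded. The hypothesis $|a_n|\le1$ ensures that little is lost with those rows.

\section{Reduction to main proposition}\label{sred}
We may assume that $a_n=0$ when $(n,q)>1$. Let $\mathcal X$ be the set of $\xi=(t,\chi)$ with $t\in\Z$ and $|t|<4T$. Put $w_\xi=1-|t|/(4T)$ and $D(\xi)=D_N(t,\chi)$, and let
\[
\fm=\{\xi\in\mathcal X:|D(\xi)|^2\le NQ^{1/4}\},\qquad \fM=\mathcal X\setminus\fm,\qquad \cM=\sum_{\xi\in\fm}w_\xi^2|D(\xi)|^6.
\]

\begin{proposition}\label{main}
With $N$ and $Y$ as in Theorem \ref{LV}, we have $\cM\lap Q^{3/4}Y^{-1/4}N^4$.
\end{proposition}

Let $D'$ be any polynomial supported on $n\sim N$ whose coefficients have $\ell^2$ norm $O(N^{1/2})$. By \eqref{HMH} for its square, $|D'|\ge V$ holds at $\lap N^4V^{-4}+QN^8V^{-12}$ points of $\mathcal X$. The two terms agree when $V^2=NQ^{1/4}$. Summing dyadically gives, in turn,
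\begin{equation}\label{mom}
\sum_{\fm}|D|^{12}\lap QN^8,\qquad |\fM|\lap N^2Q^{-1/2},\qquad \sum_{\fM}|D'|^4\lap N^4.
\end{equation}

\begin{proof}[Proof of Theorem \ref{LV} assuming Proposition \ref{main}]
For sets of pairs with $t\in\Z$ and $|t|\le 2T$, the bound follows from the proposition and \eqref{mom}. In general let $t_0$ be an integer nearest to $t$, and let $D^{(h)}$ have coefficients $a_n\log^h(n/N)$. Taylor expansion gives $|D_N(t,\chi)|\le\sum_{h\ge0}2^{-h}|D^{(h)}(t_0,\chi)|/h!$. So for each element of $W$ there is an $h$ with $|D^{(h)}(t_0,\chi)|\ge2^hV/3$. Apply the integer case and sum over $h$.
\end{proof}

The proof of the proposition uses the parameters
\begin{gather*}
P=\frac{(QY)^{1/2}}N,\qquad Z=Y^2,\qquad L=\frac P{Y^3},\qquad J=4PN,\qquad \delta=\frac1{LZN},\\
X=\Big(\frac NP\Big)^{1/2},\qquad \Lambda=\frac{N^3}{QX}.
\end{gather*}
Thus $LPZ=Q/N^2$, $J\delta=4Y$ and $\Lambda^2=NY^2/P^3$, and our goal is $\cM\lap QN^3X$. By \eqref{MVT} for $D^3$ we have $\cM\lap N^6$. We may therefore assume that
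\begin{equation}\label{assume}
\Lambda\ge1,\qquad \cM\ge QN^3X=N^6/\Lambda.
\end{equation}
When $Y>1$, its definition gives
\begin{equation}\label{cond}
Y^9\le P,\qquad \Lambda^4Y^{23}\le N,\qquad NY^6\le P^4,\qquad \Lambda^2Y^4\le P,
\end{equation}
the last two being equivalent. The first holds for $Y=1$ as well. Together with $\Lambda\ge1$ it shows that in all cases
\begin{equation}\label{easy}
P^2\le N,\qquad X\ge P^{1/2}\ge Y^4,\qquad \Lambda^2Y^3\le N,\qquad L^3\ge P^2.
\end{equation}
From now on $p\sim P$ and $k\sim Z$ denote primes, $n\sim N$, and $0<|l|<L$.

\section{The function $g$ and a family of bilinear forms}
Let $G=(\Z/q\Z)^\times\times\mathbb R_{>0}$, with the measure $\varphi(q)^{-1}\sum_b dv/v$ on points $(b,v)$. Positive integers prime to $q$ embed diagonally, and $\xi(b,v)=\chi(b)v^{it}$ is a character of $G$. Define
\[
\alpha(b,v)=(b-v)/q\in\mathbb R/\Z,
\]
so that $\alpha(ny)=n\alpha(y)$. A \emph{window} is a subset of $G$ given by $v_0\le v\le v_1$, where $1/16\le v_0\le v_1\le 1000v_0$. Integrals over $G$ are taken over windows. For $\Theta\ge0$ we have
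\begin{equation}\label{push}
\int\Theta(\alpha(y))\,dy\ll\frac q{\varphi(q)}\int_0^1\Theta\lap\int_0^1\Theta.
\end{equation}
Let $G_0$ be the window $1/16\le v\le16$, and put
\[
g=\cM^{-1/2}\sum_{\xi\in\fm}w_\xi\overline{D(\xi)}^{\,2}D(\xi)\,\xi,\qquad U(z)=\frac1N\sum_n|g(zn)|^2\quad(z\in G_0).
\]
Here $g(zn)$ is read as $0$ if $(n,q)>1$. By Parseval, $\int|g|^2\ll1$ and $\int_{G_0}U\ll1$. The bound $|a_n|\le1$ prevents $g$ from concentrating.

\begin{lemma}\label{flat}
\emph{(a)} If $\mathcal S$ is a subset of a window of measure $\mu$, then $\int_{\mathcal S}|g|^2\lap\Lambda\mu^{1/2}+X^{-1}$.

\emph{(b)} We have $U\le U_1+U_2$ with $U_i\ge 0$, $\sup U_1\lap\Lambda$ and $\int_{G_0}U_2\lap X^{-1}$.
\end{lemma}

\begin{proof}
Let $b_m\lap1$, for $N^2<m\le4N^2$, be the coefficients of $D^2$. Write $\cM^{1/2}g=f-f_{\fM}$, where $f$ and $f_\fM$ are the corresponding sums over $\mathcal X$ and $\fM$. Then $f(y)=\sum_{m,n}\overline{b_m}a_n\mathcal K(yn/m)$, where the Fej\'er kernel $\mathcal K=\sum_{\mathcal X}w_\xi\xi$ has integral $O(1)$ and
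\[
0\le\mathcal K(b,v)\ll\mathbf 1_{b=1}\,Q\big(1+T\|\tfrac{\log v}{2\pi}\|\big)^{-2}.
\]
Let $f_d$ be the part of $f$ with $(m,n)=d$. The fractions $m/n$ in $f_d$ that lie in one class modulo $q$ have logarithms $\gg qd^2/N^3$ apart, all in an interval of length $\log 8<\pi$. Hence
\[
\|f_d\|_\infty\lap Q+N^3/d^2,\qquad\|f_d\|_1\lap N^3/d^2.
\]
So $f'=\sum_{d\le N^3/Q}f_d$ has $\|f'\|_\infty\lap N^3$. For larger $d$ we have $\|f_d\|_2^2\lap QN^3/d^2$, and therefore $\|f-f'\|_2^2\lap QN^3$.

By \eqref{mom}, the coefficients of $f_\fM$ have $\ell^{4/3}$ norm $\lap N^3$. The Hausdorff--Young inequality gives $\|f_\fM\|_4\lap N^3$. If $\sum|c_n|^2=N$, then H\"older's inequality and \eqref{mom} give $|\sum_nc_nf_\fM(zn)|\lap N^4$. By duality, $N^{-1}\sum_n|f_\fM(zn)|^2\lap N^6$.

Put $g_1=\cM^{-1/2}(f'-f_\fM)$ and $g_2=g-g_1$. By \eqref{assume},
\[
\int|g_1|^4\lap\Lambda^2,\qquad\frac1N\sum_n|g_1(zn)|^2\lap\Lambda,\qquad\int|g_2|^2\lap X^{-1}.
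\]
Both claims follow.
\end{proof}

Let
\[
\Psi(\theta)=\frac1L\sum_{l}\Big(1-\frac{|l|}L\Big)\E_p\E_k\,e(lpk\theta),\qquad
B(z)=\sup_{u,u'}\Big|\sum_{n,n'}\Psi(\alpha(z)nn')u'(n)u(n')\Big|,
\]
where the supremum is over vectors with $|u(n)|,|u'(n)|\le N^{-1/2}|g(zn)|$.

\begin{lemma}\label{red}
We have $\cM/(QN^3)\lap X+\int_{G_0}B(z)\,dz$.
\end{lemma}

\begin{proof}
Let $h(y)=N^{-1/2}\sum_n\overline{a_n}\,g(y/n)$. For $|s|\le c/T$, with $c$ a small constant,
\[
\operatorname{Re}\sum_mb_mh(m,me^s)=(N\cM)^{-1/2}\sum_{\fm}w_\xi|D(\xi)|^6\cos(st)\gg(\cM/N)^{1/2},
\]
where $m$ is prime to $q$. Hence $\sum_m|h(m,me^s)|^2\gtrapprox\cM/N^3$. The arcs $\{(m,me^s):|s|\le c/T\}$ are disjoint, since $N^2\le Q$. On them $\|\alpha(y)\|\le8c/(LPZ)$, so that $L^{-1}+\Psi(\alpha(y))\gg1$. Moreover $L^{-1}+\Psi\ge0$ everywhere, being an average of Fej\'er kernels. Take a smooth $\omega\ge0$ supported in $[1/4,16]$ and equal to $1$ on $[1/2,8]$. Integrating over $s$, we get
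\[
\frac{\cM}{QN^3}\lap\int\big(L^{-1}+\Psi(\alpha(y))\big)\,\omega(v/N^2)|h(y)|^2\,dy,\qquad y=(b,v).
\]
By Parseval, H\"older, \eqref{mom}, \eqref{assume} and \eqref{easy}, the term $L^{-1}$ contributes
\[
\ll\frac1{LN\cM}\sum_\fm w_\xi^2|D|^8\lap\frac1{LN}\Big(\frac{QN^8}{\cM}\Big)^{1/3}\le\frac1L\Big(\frac{N^2}X\Big)^{1/3}\le X.
\]
In the other term, expand $|h|^2$ and substitute $y=znn'$. It becomes
\[
\frac1N\int_{G_0}\sum_{n,n'}\Psi(\alpha(z)nn')\,\omega(vnn'/N^2)\,\overline{a_ng(zn)}\,a_{n'}g(zn')\,dz,\qquad z=(b,v).
\]
Mellin inversion of $\omega$ separates $n$ from $n'$ at bounded cost, so this is $\ll\int_{G_0}B$.
\end{proof}

\section{Rational approximations to $\alpha$}
We first count approximations to $\alpha(z)$ with the weight $|g|^2$.

\begin{lemma}\label{count}
Let $R\le J$, $0<\eta\le\delta$ and $E\ge1$. Let $\nu(z,n)$ be the number of reduced fractions $a/r$ with $r\le R$, $|r\alpha(z)-a|\le\eta$ and $(n,r)\ge E$, for any fixed real lift of $\alpha(z)$. Then
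\[
\int_{G_0}\frac1N\sum_n|g(zn)|^2\nu(z,n)\,dz\lap\frac{R\eta}E+\Lambda\Big(\frac{R\eta}N\Big)^{1/2}+\frac{\min(1,R/N)}X.
\]
\end{lemma}

\begin{proof}
Substitute $y=zn=(b,v)$, with $0\le b<q$, and put $\beta=(b-v)/q$. We count the triples $(n,r,a)$ for fixed $y$. Write $z=(b',v/n)$, where $nb'=b+qs$, and use the lift $\alpha=(b'-v/n)/q$. Then $n\alpha=\beta+s$. The integer $d=an-rs$ satisfies
\[
|r\beta-d|\le2N\eta,\qquad(r,d)=(r,n),\qquad qd-br=n(qa-b'r).
\]
The last quantity is not zero. Otherwise $r=q$ and $a=b'$, which gives $|r\alpha-a|=v/n\ge1/16>\delta$. By the divisor bound, each pair $(r,d)$ therefore arises from $\lap1$ triples.

Consider the pairs with $E'\le(r,d)<2E'$, where $E\le E'\le\min(2N,R)$. Dividing by $(r,d)$ gives a primitive vector $(r_0,d_0)$ with $1\le r_0\le R/E'$ and $|r_0\beta-d_0|\le2N\eta/E'$. Let $\mathcal S$ be the set of $y$ for which such a vector exists. By (L) there are $\ll RN\eta/E'^2+\mathbf 1_{\mathcal S}(y)$ of them, and by \eqref{push} the measure of $\mathcal S$ is $\lap RN\eta/E'^2$. By Lemma \ref{flat}(a), this range contributes
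\[
\lap\frac{E'}N\Big(\frac{RN\eta}{E'^2}+\frac{\Lambda(RN\eta)^{1/2}}{E'}+\frac1X\Big).
\]
Now sum dyadically over $E'$.
\end{proof}

Let $\cB=\cB(\alpha)=\{1\le j\le J:\|\alpha j\|\le\delta\}$. To $j\in\cB$ attach the fraction $c/j=a/r$ in lowest terms, where $c$ is the integer nearest to $\alpha j$. Put $j$ in $\cB_0$ if $r<J/Y$, and in $\cB_1$ otherwise. For any function $F\ge0$ of $j$, $r$ and $a\bmod r$,
\begin{equation}\label{avg}
\int_0^1\sum_{j\in\cB_1}F(j,r,a)\,d\alpha\le\sum_{j\le J}\ \sum_{r\mid j,\ r\ge J/Y}\frac{2\delta}j\sideset{}{^*}\sum_{a\bmod r}F(j,r,a).
\end{equation}

\begin{corollary}\label{bohr}
If $\cB_1\neq\emptyset$ then $|\cB|\ll Y$. Moreover, with $\alpha=\alpha(z)$,
\[
\int_{G_0}U(z)|\cB_0|^{1/2}\,dz\lap1,\qquad\int_{G_0}U(z)\sum_{j\in\cB_1}\frac Jr\,dz\lap Y.
\]
\end{corollary}

\begin{proof}
The points $(j,c)$ lie in a parallelogram of area $16Y$. If two are independent, (L) gives $|\cB|\ll Y$. Otherwise they share one fraction $a/r$, and $|\cB|\le J/r\le Y$ if $\cB_1\ne\emptyset$.

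A fraction attached to between $H$ and $2H$ elements of $\cB$ has $r\le J/H$ and $|r\alpha-a|\le\delta/H$. For the first integral, apply Lemma \ref{count} with $R=J/\max(H,Y)$, $\eta=\delta/H$ and $E=1$. Such fractions contribute
\[
\lap H^{1/2}\Big(\frac1H+\frac\Lambda{(HN)^{1/2}}+\frac{\min(1,P/H)}X\Big)\ll1
\]
by \eqref{easy}. For the second, restrict also to $m\le J/r<2m$, where $H\ll m\le Y$, and take $R=J/m$. The contribution is $\lap Y+\Lambda Y^{3/2}N^{-1/2}+Y^2/X\ll Y$. Sum dyadically over $H$ and $m$.
\end{proof}

\section{The matrices $\Gamma_j$ and their singular values}
For $u=(u(n))_{n\sim N}$ define a sequence supported on $(PN,4PN]$ by
\[
Su(w)=P^{-1/2}\sum_{pn=w}u(n).
\]
Define $S_j$ in the same way, omitting the primes $p\mid j$. Then $\|S\|,\|S_j\|\lap1$ and $\|S-S_j\|\lap P^{-1/2}$. Let $\Gamma_j=S_j^*\tau_jS_j$, where $\tau_j$ is translation by $j$. Explicitly,
\[
\Gamma_j(n,n')=P^{-1}\#\{(p,p'):pn-p'n'=j,\ p\nmid j,\ p'\nmid j\}.
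\]

\begin{lemma}\label{walks}
We have $\sum_{j\le J}\tr\big((\Gamma_j\Gamma_j^*)^3\big)\lap J(NP^{-3}+P^{1/2})$.
\end{lemma}

\begin{proof}
A nonzero entry has $(n,j)=(n',j)$. So $\Gamma_j$ is the direct sum of blocks $\Gamma_{j,e}$, supported on $(n,j)=e$. Fix $e\le2N$, put $N'=N/e$ and $J'=J/e$, and let $T_h=\sum_{j}\tr((\Gamma_{j,e}\Gamma_{j,e}^*)^h)$. We claim that
\begin{equation}\label{Th}
T_h\lap J'\big(N'P^{-h}+1+P^{2h-3}/N'\big)\qquad(h=1,2,3).
\end{equation}
Since $\|\Gamma_j\|\lap1$, we have $T_3\lap T_2\lap T_1$. Use $h=1$ if $N'\le P$, $h=2$ if $P<N'\le P^{5/2}$, and $h=3$ otherwise. This gives $T_3\lap J'(NP^{-3}+P^{1/2})$, and the lemma follows on summing over $e$.

For $h=1$, the quantity $P^2T_1$ is at most the number of solutions of $(p_1-p_2)n=(p_3-p_4)n'$ with $e\mid n$ and $e\mid n'$. This is $\lap N'^2P^2+N'P^3$, as required.

Let $h\in\{2,3\}$. Let $\tilde S$ be the restriction of $S_j$ to the block, and put $A_0=P\tilde S\tilde S^*$ and $A_1=\tau_jA_0\tau_j^*$. Then $P^{2h}T_h=\sum_j\tr((A_0A_1)^h)$. This counts closed walks $w_0,w_1,\dots,w_{2h}=w_0$ with
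\[
w_{i-1}-c_i=p_in_i,\qquad w_i-c_i=p_i'n_i,\qquad(n_i,j)=e,\qquad p_i,p_i'\nmid j,
\]
where $c_i=0$ for odd $i$ and $c_i=j$ for even $i$.

The matrices $A_0,A_1$ are positive semidefinite, with nonnegative entries, diagonal entries $\lap1$ and norm $\lap P$. For given $j$, the number of walks with some $p_i=p_i'$ is therefore
\[
\lap\tr\big(A_1(A_0A_1)^{h-1}\big)+\tr\big(A_0(A_1A_0)^{h-1}\big)\lap P\tr\big((A_0A_1)^{h-1}\big).
\]
They contribute $\lap T_{h-1}/P$ to $T_h$, which is acceptable.

Now suppose that $\lambda_i=p_i'/p_i\neq1$ for all $i$. Put $\rho_i=\lambda_{i+1}\cdots\lambda_{2h}$, and define the integers
\[
a=\prod_{i\ge2}p_i',\qquad c=\prod_{i\ge2}p_i,\qquad b=c\sum_{i=1}^{2h}(-1)^i\rho_i.
\]
These do not involve $p_1,p_1'$. Composing the steps $2,\dots,2h$ gives $cw_{2h}=aw_1+bj$, so
\begin{equation}\label{close}
(cp_1-ap_1')\,n_1=bj.
\end{equation}
A walk is determined by its primes, $n_1$ and $j$.

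\emph{Case 1: $b\ne0$.} As $(n_1/e,j/e)=1$, the number $d=be/n_1$ is a divisor of $b$, and $cp_1-ap_1'=dj/e$. Fix the other $4h-2$ primes, and then $d$ in $\lap1$ ways. The pair $(p_1,p_1')$ now determines the walk. It lies in a lattice of determinant $|d|/(a,c,d)$, and in the region $|p_1'|\le2P$, $|cp_1-ap_1'|\le|d|J'$, of area $\ll|d|J'P^{2-2h}$. Different pairs of distinct primes are not proportional, so (L) leaves $\ll1+(a,c)J'P^{2-2h}$ choices. By the divisor bound, $(a,c)$ is $\lap1$ on average over the other primes. The total is $\lap P^{4h-2}+J'P^{2h}$, which is acceptable.

\emph{Case 2: $b=0$.} By \eqref{close}, $p_i'=p_{\pi(i)}$ for a permutation $\pi$ without fixed points. We claim that there are $O(P^{h+2})$ choices of primes. This is clear for $h=2$. For $h=3$ it suffices to show that $\sum_{i=1}^6(-1)^i\rho_i$ is not identically zero as a Laurent polynomial in $p_1,\dots,p_6$. Cyclically adjacent monomials $\rho_i$ differ, so identical vanishing would force $\rho_2=\rho_5$ and $\rho_3=\rho_6$. Then $p_{\pi(3)}/p_3=p_{\pi(6)}/p_6$ identically, which the exponent of $p_3$ rules out.

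Given the primes, $n_1$ and $n_2$ determine $j=p_1'n_1-p_2n_2$. They are multiples of $e$, and $p_3$ divides $w_2=p_1'n_1+(p_2'-p_2)n_2$. Since $0<|p_2'-p_2|<p_3$ and $p_3\nmid e$, there are $\ll N'(1+N'/P)$ such pairs. This case contributes $\ll P^{2-h}N'(1+N'/P)$ to $T_h$, which proves \eqref{Th}.
\end{proof}

Let $\Pi_j$ be the orthogonal projection onto the span of the left and right singular vectors of $\Gamma_j$ with singular value greater than $1/Y$. It depends on $j$ but not on $\alpha$. By Lemma \ref{walks},
\begin{equation}\label{rank}
\sum_{j\le J}\rank\Pi_j\lap J\Delta,\qquad\Delta=Y^6(NP^{-3}+P^{1/2}).
\end{equation}

Call an integer $x$ with $0<|x|\le2LN$ a \emph{row}. For a set $\cR$ of rows, define a positive semidefinite matrix $\cG_\cR$, depending on $\alpha$, by
\[
\cF u(x)=\E_k\sum_wSu(w)e(\alpha xkw),\qquad\langle\cG_\cR u,u\rangle=\frac1{LN}\sum_{x\in\cR}|\cF u(x)|^2.
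\]
Open $\Psi$ in the sum defining $B(z)$. By Cauchy--Schwarz in $(l,n)$ and the divisor bound, the terms with $ln\in\cR$ contribute
\begin{equation}\label{CS}
\lap X\Big(\frac1L\sum_{ln\in\cR}|u'(n)|^2\Big)^{1/2}\|\cG_\cR\|^{1/2}\|u\|.
\end{equation}

\begin{lemma}\label{first}
For every $\alpha$, $\cR$ and $u$,
\[
\langle\cG_\cR u,u\rangle\lap(1+|\cB_0|)\|u\|^2+\sum_{j\in\cB_1}\|\Pi_ju\|^2.
\]
In particular, $\|\cG_\cR\|\lap Y+|\cB_0|$.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz in $k$ and merge $xk$ into one variable, of size at most $4/\delta$. By Poisson summation the left side is
\[
\lap\delta\sum_{x\in\Z}\psi(\delta x)\Big|\sum_wSu(w)e(\alpha xw)\Big|^2\ll\|Su\|^2+\sum_{j\in\cB}|\langle\tau_jSu,Su\rangle|.
\]
The term $j$ is $\lap(P^{-1/2}+Y^{-1})\|u\|^2+\|\Pi_ju\|^2$. Finally $P^{1/2}\ge Y$ and $|\cB_1|\ll Y$.
\end{proof}

\section{The contribution of the large singular values}\label{ssecond}
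In this section we assume that $Y\ge Q^{\epsilon_0}$ for a fixed $\epsilon_0>0$, on which constants may depend. Let $J/Y\le r\le J$, $m=J/r$ and $\kappa_t=(1+t^2/m^2)^{-1}$. For $s\in\Z/r\Z$ define a positive semidefinite matrix $V_r(s)$ by
\[
\Phi_t(s)=\sum_wSu(w)w^{it}e(sw/r),\qquad\langle V_r(s)u,u\rangle=\sum_{t\in\Z}\kappa_t\big|\E_k\,k^{it}\Phi_t(ks)\big|^2.
\]
Suppose that $\alpha=a/r+\beta$ with $|\beta|\le\delta/r$. For a row $x$ and $w'\in(ZPN,8ZPN]$ we have $|\beta xw'|\le4m$. As a function of $\log w'$, the factor $e(\beta xw')$ therefore extends to a bounded $2\pi$-periodic function with derivative $O(m)$. Thus $e(\beta xw')=\sum_tc_tw'^{\,it}$ with $\sum_t|c_t|^2/\kappa_t\ll1$. Taking $w'=kw$ and applying Cauchy--Schwarz, we get
\begin{equation}\label{dom}
|\cF u(x)|^2\ll\langle V_r(ax)u,u\rangle.
\end{equation}
The primes $k$ were introduced to gain a factor $Y$ in the mean of $V_r$.

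\begin{lemma}\label{mean}
Let $v_r=\big\|r^{-1}\sum_{(s,r)\le Y^2}V_r(s)\big\|$. Then $v_r\lap m/Y+m^2\varrho_r$, for numbers $\varrho_r\ge0$ satisfying $\sum_{R\le r\le2R}\varrho_r\lap RP^{-1/2}$.
\end{lemma}

\begin{proof}
We have $0\le\sum_t\kappa_te^{it\theta}\ll me^{-m|\theta|}$ for $|\theta|\le\pi$. For $c$ supported on $(PN,4PN]$ this gives
\begin{equation}\label{hyb}
\sum_t\kappa_t\,\E_s\Big|\sum_wc(w)w^{it}e(sw/r)\Big|^2\ll m\sum_{w\equiv w'\,(r)}|c(w)c(w')|e^{-|w-w'|/r}\ll m\|c\|^2.
\end{equation}
Since $\E_s|\Phi_t(ks)|^2\le k\,\E_s|\Phi_t(s)|^2$, the primes $k\mid r$ contribute $\lap m/Z$ to $v_r$. For the other $k$, replacing $S$ by $S_r$ costs $\lap m/P$. Both are acceptable, so we discard the primes dividing $r$. Let $\|u\|=1$.

Write $\Phi_t=\sum_{\chi\bmod r}\Phi_{t,\chi}$, where $\Phi_{t,\chi}(s)=\varphi(r)^{-1}\sum_b^*\overline\chi(b)\Phi_t(bs)$. These components are orthogonal on any set of $s$ that is invariant under multiplication by units. Put
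\[
A(\chi)=\E_k\,\chi(k)k^{it},\qquad C(\chi)=P^{-1}\sum_p\chi(p)p^{it},\qquad c_\chi(x)=\sum_{b\bmod r}\chi(b)e(bx/r).
\]
The average over $k$ multiplies $\Phi_{t,\chi}$ by $A(\chi)$, and
\[
\Phi_{t,\chi}(s)=\frac{P^{1/2}C(\chi)}{\varphi(r)}\sum_nu(n)n^{it}c_{\overline\chi}(sn).
\]
Let $\chi$ be induced by the primitive character $\chi^*$ modulo $f$. Then $|A(\chi)-A(\chi^*)|\lap1/Z$ and $|C(\chi)-C(\chi^*)|\lap1/P$. For given $t$, call $\chi$ \emph{exceptional} if $|A(\chi^*)|^2>1/Y$. By \eqref{hyb}, the other characters contribute $\lap m/Y$.

The Gauss sum $c_\chi(x)$ vanishes unless $(x,r)$ divides $r/f$, and $|c_\chi(x)|\le f^{1/2}(x,r)$; see \cite[Theorem 9.12]{MV}. So for $(s,r)\le Y^2$,
\[
|c_{\overline\chi}(sn)|^2\le\min(r,2fNY^2)\,(s,r)(n,r).
\]
As $2NY^2/r\le Y^3/P\le P^{-1/2}$, Cauchy--Schwarz in $n$ gives
\[
\frac1r\sum_{(s,r)\le Y^2}|\Phi_{t,\chi}(s)|^2\lap m\,|C(\chi)|^2\min(1,fP^{-1/2}).
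\]
The exceptional characters therefore contribute $\lap m^2\varrho_r$, where
\[
\varrho_r=\sum_t\frac{\kappa_t}m\sum_{\chi\text{ exceptional}}|A(\chi^*)|^2\big(|C(\chi^*)|^2+P^{-2}\big)\min(1,fP^{-1/2}).
\]

For $R\le r\le2R$ the weights $\kappa_t/m$ are comparable and have sum $O(1)$, so we may fix $t$. Restrict to $F\le f<2F$, and let $h\ge1$ be least with $Z^hP\ge F^2$. Then $h\ll_{\epsilon_0}1$ and $Y^{h-1}\le\max(1,FP^{-1/2})$. By the multiplicative large sieve \cite[Theorem 7.13]{IK}, the sum of $|A|^2(|C|^2+P^{-2})$ over the exceptional primitive characters in this range is at most
\[
Y^{h-1}\sum_{f<2F}\ \sideset{}{^*}\sum_{\chi\bmod f}|A(\chi)|^{2h}\big(|C(\chi)|^2+P^{-2}\big)\lap Y^{h-1}\Big(1+\frac{F^2}{Z^hP}\Big)\ll\max(1,FP^{-1/2}).
\]
Each such character occurs for at most $2R/F$ moduli $r$. The range therefore contributes
\[
\lap\frac RF\min(1,FP^{-1/2})\max(1,FP^{-1/2})=RP^{-1/2}.\qedhere
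\]
\end{proof}

We now average over the numerator $a$. Put $\mu=\Lambda^{-2}Y^{-3}$.

\begin{lemma}\label{sample}
For each $j\le J$ and each $r\mid j$ with $r\ge J/Y$, there are a set $\cH_{j,r}\subset\Z/r\Z$ with $|\cH_{j,r}|\le\mu r$ and numbers $\varepsilon_{j,r}(a)\ge0$ with
\[
\frac1r\sideset{}{^*}\sum_{a\bmod r}\varepsilon_{j,r}(a)\lap\Lambda Y^{9/2}J^{-1/2}\rank\Pi_j
\]
such that the following holds. Let $(a,r)=1$ and $|r\alpha-a|\le\delta$. If every $x\in\cR$ has $(x,r)\le Y^2$ and $ax\notin\cH_{j,r}$, then
\[
\|\Pi_j\cG_\cR\Pi_j\|\ll v_r\,(1+\varepsilon_{j,r}(a)).
\]
\end{lemma}

\begin{proof}
Let $d=\rank\Pi_j$. We may suppose that $dv_r>0$, since otherwise $\Pi_j\cG_\cR\Pi_j=0$ by \eqref{dom}. The matrices $V'(s)=\mathbf 1_{(s,r)\le Y^2}\Pi_jV_r(s)\Pi_j$ have $\E_s\tr V'(s)\le dv_r$. So the set
\[
\cH_{j,r}=\{s:\tr V'(s)>dv_r/\mu\}
\]
has at most $\mu r$ elements. Set $V'(s)=0$ on this set, and expand $V'(s)=\sum_{b\bmod r}\widehat V(b)e(bs/r)$. Then $\|\widehat V(0)\|\le v_r$. Parseval's identity for the Hilbert--Schmidt norm gives
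\[
\sum_b\|\widehat V(b)\|^2\le\E_s(\tr V'(s))^2\le(dv_r)^2/\mu.
\]
By \eqref{dom}, positivity and Poisson summation,
\[
\|\Pi_j\cG_\cR\Pi_j\|\ll\Big\|\frac1{LN}\sum_{x\in\Z}\psi\Big(\frac x{LN}\Big)V'(ax)\Big\|\ll v_r+\sum_{0<|h|\le r/(LN)}\|\widehat V(ha^{-1})\|.
\]
Call the last sum $v_r\varepsilon_{j,r}(a)$. The map $a\mapsto ha^{-1}$ is at most $(h,r)$-to-one. Hence Cauchy--Schwarz gives
\[
\frac1r\sideset{}{^*}\sum_a\varepsilon_{j,r}(a)\le\sum_{0<|h|\le r/(LN)}d\Big(\frac{(h,r)}{r\mu}\Big)^{1/2}\lap\frac{d\,r^{1/2}}{LN\mu^{1/2}}.
\]
Since $LN=J/(4Y^3)$ and $r\le J$, this is the stated bound.
\end{proof}

\section{Proof of main proposition}
By Lemma \ref{red} it suffices to prove that $\int_{G_0}B\lap X$. Taking all rows in \eqref{CS}, Lemma \ref{first} and Corollary \ref{bohr} give $\int_{G_0}B\lap XY^{1/2}$. We may therefore assume that $Y\ge Q^{\epsilon_0}$, with $\epsilon_0>0$ fixed but arbitrarily small. Then \eqref{cond} and Section \ref{ssecond} apply.

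For $\alpha=\alpha(z)$, let $\cR$ consist of the rows $x$ such that $(x,r)\le Y^2$ and $ax\notin\cH_{j,r}$ for every $j\in\cB_1$. Put
\[
\theta=\|\cG_\cR\|,\qquad U'(z)=\frac1{LN}\sum_{ln\notin\cR}|g(zn)|^2.
\]
If some row lies outside $\cR$, then $\cB_1\neq\emptyset$, so $|\cB|\ll Y$. Applying \eqref{CS} to $\cR$ and to its complement, with Lemma \ref{first} for the latter, we get
\begin{equation}\label{split}
B(z)\lap X\big(U\theta^{1/2}+(YUU')^{1/2}\big)\le X\big(U\theta^{1/2}+U+YU'\big).
\end{equation}

\subsection{The discarded rows}
We show that $\int_{G_0}U'\lap1/Y$. First,
\[
\mathbf 1_{(ln,r)>Y^2}\ll\frac{(l,r)}{Y^2}\sum_{E=2^i\le Y^2}E\,\mathbf 1_{(n,r)\ge E}.
\]
Sum over $l$ and apply Lemma \ref{count} with $R=J$ and $\eta=\delta$. By \eqref{easy}, the rows with a large common divisor contribute $\lap Y^{-1}+\Lambda(Y/N)^{1/2}+X^{-1}\ll1/Y$.

Next fix $l$ and $n$. At most $\mu r\,(ln,r)$ residues $a$ have $aln\in\cH_{j,r}$. By \eqref{push} and \eqref{avg}, the set of $z$ for which this happens for some $j\in\cB_1$ has measure
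\[
\lap\sum_{j\le J}\sum_{r\mid j}\frac{\delta\mu r}j\,(ln,r).
\]
On average over $l$ and $n$ this is $\lap Y\mu$. Apply Lemma \ref{flat}(a) to the dilate of the set by $n$, and then Cauchy--Schwarz in $(l,n)$. These rows contribute $\lap\Lambda(Y\mu)^{1/2}+X^{-1}\ll1/Y$.

\subsection{The retained rows}
Let $u$ be a unit eigenvector of $\cG_\cR$ with eigenvalue $\theta$. Then $\cG_\cR\ge\theta uu^*$, so $\theta\|\Pi_ju\|^2\le\|\Pi_j\cG_\cR\Pi_j\|$. Multiply the inequality of Lemma \ref{first} by $\theta$ and use Lemma \ref{sample}. This gives
\[
\theta^2\lap(1+|\cB_0|)\,\theta+\Big(\sum_{j\in\cB_1}v_r\Big)\Big(1+\sum_{j\in\cB_1}\varepsilon_{j,r}(a)\Big).
\]
Hence $\theta\lap1+|\cB_0|+\sum_{j\in\cB_1}(v_r+\varepsilon_{j,r}(a))$. We also know that $\theta\lap Y+|\cB_0|$. By Lemma \ref{mean},
\begin{equation}\label{theta}
\theta^{1/2}\lap1+|\cB_0|^{1/2}+\frac1Y\sum_{j\in\cB_1}\frac Jr+\min(Y,\Theta(\alpha)),
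\end{equation}
where $\Theta(\alpha)=\sum_{j\in\cB_1}\big((J/r)^2\varrho_r+\varepsilon_{j,r}(a)\big)$. By Corollary \ref{bohr}, the first three terms of \eqref{theta} have integral $\lap1$ against $U$.

By \eqref{avg}, \eqref{rank} and Lemmas \ref{mean} and \ref{sample},
\[
\int_0^1\Theta\lap\delta\sum_{J/Y\le r\le J}\frac{J^2}{r^2}\varrho_r+\delta\Lambda Y^{9/2}J^{1/2}\Delta\lap Y^2P^{-1/2}+\Lambda Y^{11/2}J^{-1/2}\Delta.
\]
Both terms are $O(1/\Lambda)$. For the first this is the last condition in \eqref{cond}. For the second we need $\Lambda^4Y^{23}(P+N^2P^{-6})\ll PN$. This holds because $\Lambda^4Y^{23}\le N$ and
\[
\Lambda^4Y^{23}N=(\Lambda^2Y^4)^2(NY^6)Y^9\le P^7.
\]
Lemma \ref{flat}(b) and \eqref{push} now give
\[
\int_{G_0}U\min(Y,\Theta)\lap\Lambda\int_0^1\Theta+\frac YX\lap1.
\]
So $\int_{G_0}U\theta^{1/2}\lap1$, and \eqref{split} yields $\int_{G_0}B\lap X$. This proves Proposition \ref{main}, and with it Theorem \ref{LV}. \qed

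\section{The uniform estimate and application to Dirichlet $L$-functions}
\subsection{Proof of Theorem \ref{UNI}}
Put $A=56/25$, $u=1-\sigma$ and $N=Q^\nu$.

\smallskip
\noindent\textbf{Case 1: $28/75\le\nu\le1/2$.} Write $Y=Q^y$. By \eqref{MVT} for $D_N^2$ and by Theorem \ref{LV},
\[
|W|\lap Q^{2u}+\min\big(Q^{1-2\nu+4\nu u},\ Q^{(3-y)/4-2\nu+6\nu u}\big).
\]
Bound the minimum by the geometric mean with weight $\lambda=(A-4\nu)/(2\nu)\in[0,1]$ on the second entry. The resulting exponent is $Au+1-2\nu-\lambda(1+y)/4$. It is at most $Au$ provided that
\[
y(A-4\nu)\ge16(\tfrac25-\nu)(\nu-\tfrac7{20}).
\]
This is clear for $\nu\ge2/5$. For $x=2/5-\nu>0$ it reads
\[
y(4+25x)\ge5x(1-20x),\qquad\text{where}\quad y=\min\Big(\frac{1+10x}{85},\ \frac{1+35x}{120},\ \frac{5x}4\Big).
\]
The third value of $y$ plainly satisfies it. The first two require $8750x^2-360x+4\ge0$ and $12875x^2-435x+4\ge0$. Both quadratics have negative discriminant.

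\smallskip
\noindent\textbf{Case 2: $\eta\le\nu<28/75$.} Let $h$ be the largest integer with $\gamma=h\nu\le28/25$. Then $3\le h\ll_\eta1$, so $\gamma\ge21/25>5/6$. Split $D_N^h$ into $h$ dyadic blocks, with coefficients $\lap1$. For lengths at least $Q^{5/6}$, the term $Q^{1/2}N^3$ dominates the inner bracket of \eqref{CGL}. So \eqref{MVT} and \eqref{CGL} give
\[
|W|\lap Q^{Au}+\min\big(Q^{1-\gamma+2\gamma u},\ Q^{1/2-\gamma+4\gamma u}\big).
\]
Take the geometric mean with weight $A/(2\gamma)-1\in[0,1]$ on the second entry. The exponent is
\[
Au-(\gamma-\tfrac7{10})(\gamma-\tfrac45)/\gamma\le Au.
\]
This proves the theorem. \qed

\subsection{Proof of Corollary \ref{ZD}}
Summing over the divisors of $q$, we may restrict to primitive characters. We use the zero-detection method \cite[Chapter 12]{Mo}, with mollifier of length $Q^\epsilon$ and smoothing parameter $Q^{1/2}$, as in \cite[Sections 12.1--12.3]{CGL}. It bounds the number of zeros by
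\[
Q^{O(\epsilon)}\big(Q^{2(1-\sigma)}+|W|\big).
\]
Here $W$ is a well-spaced set on which $|D_N|\gtrapprox N^\sigma$, for some polynomial with $1$-bounded coefficients and $Q^\epsilon\le N\le Q^{1/2}\log^2Q$. If $N\le Q^{1/2}$, apply Theorem \ref{UNI} with $\sigma-\epsilon$ in place of $\sigma$. Otherwise \eqref{MVT} for $D_N^2$ gives $|W|\lap Q^{2(1-\sigma)}$. \qed

\begin{remark}\label{last}
The exponent $56/25$ is forced in our argument by $N=Q^{2/5}$, $\sigma=11/16$ and $|W|=Q^{7/10}$. At that length the exceptional characters of Lemma \ref{mean} prevent us from taking $Y>1$. At the other end, the second term of Theorem \ref{LV} improves on the mean value bound $N^6V^{-6}$ only for $N>Q^{25/67}$, compared with $N>Q^{3/8}$ when $Y$ is replaced by $1$. The exponent $2$ would require a saving for every $N>Q^{1/3+\epsilon}$, and we have not been able to obtain one.
\end{remark}

\end{document}
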